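\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sF}{\mathsf F}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dG}{{\rm d}\Gamma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

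\title{The Surface Energy and the Size of Coulomb Matter\\
with Light Bosonic Nuclei}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ nuclei of charge $z$ and $zN$ electrons in $\R^3$, with
Coulomb forces and no container. By the stability of matter the radius of such
a system is at least of order $N^{1/3}$. We prove a converse when the nuclei
are bosons of sufficiently small mass and large charge. The ground state energy
exceeds its bulk value by a positive term of order $N^{2/3}$, and in every
state of nearly minimal energy all but a small fraction of the particles form
one round drop of radius proportional to $N^{1/3}$. The mass and the charge
stay fixed as $N\to\infty$.
\end{abstract}

\section{Introduction}

We consider neutral collections of electrons and nuclei which move in all of
space and feel no forces other than their mutual Coulomb forces. It is well
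understood why such matter does not collapse. The energy per particle is
bounded below \cite{DL,LT}, the radius of a state of negative energy is at
least a constant times $N^{1/3}$ \cite{L,LSe}, and the thermodynamic limit
exists \cite{LL,HLS}.

These results do not show that matter holds together. They would be equally
true if the ground state were a chain, a sheet, or a loose aggregate whose
density tends to zero. Lieb and Thirring \cite{LT2} proved that neutral
clusters attract each other by van der Waals forces, but this gives neither a
volume proportional to $N$ nor a binding energy proportional to the surface. As
far as we know, neither property has been proved before for a many body Coulomb
Hamiltonian with any fixed masses and charges.

In this work we prove both for light, highly charged bosonic nuclei. We also
find the density, the surface tension and the shape, up to errors which are
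small uniformly for large $N$. We stress that these parameters are far from
those of real nuclei, for which the problem remains open.

The cohesion comes from Foldy's correlation energy $-{\rm const}\,\rho^{5/4}$
of the charged Bose gas \cite{F}, and is balanced by the Fermi energy of the
electrons. Physicists have used a similar balance for electron--hole liquids
\cite{ABKOS}. Foldy's formula was proved by Lieb and Solovej \cite{LS} and
Solovej \cite{S}, who also obtained the gradient term for a varying condensate.
Such formulas have a small error per unit volume, and for large $N$ this error
is much greater than the surface energy. We therefore have to compare the
energy with the exact bulk energy, which is unknown. For classical particles
with Kac interactions the analogous step away from the mean field limit was
taken in \cite{LMP} by Pirogov--Sinai theory and in \cite{HJLP} by reflection
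positivity. We use neither.

The proof is based on a gluing construction. Pieces of different quantum states
can be joined at a cost per unit area which is much smaller than the surface
tension. Given a state, we locate its liquid part by a measurement, remove the
surface, and fill space with copies of what is left. The result cannot have
less energy than the bulk. Hence the original state exceeds the bulk energy by
almost the energy of the removed surface.

Several techniques are borrowed. The local lower bound uses the sliding method
of Conlon, Lieb and Yau \cite{CLY}, and refines the estimates of \cite{LS}. As
in the work of Hasler and Solovej on boundary conditions \cite{HS}, sliding is
combined with bounds on Neumann cells which are uniform in the particle
numbers. Localizing the energy of the electric field, and screening this field
along a cut, is familiar for classical charges \cite{ACO,RS}. We fill space by
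Matheron's dead leaves model \cite{Ma}, choose cuts by De Giorgi's averaging
device, and obtain the surface tension by the Modica--Mortola argument
\cite{Mo}.

Section \ref{sec:model} contains the model and the results. The proofs are in
Section \ref{sec:proofs}.

\section{Model and Statement of Results}\label{sec:model}

The electrons are fermions with two spin states, charge $-1$ and kinetic energy
$-\Delta$. The nuclei are spinless bosons of mass $M$ and integer charge $z$.
The Hamiltonian of the neutral system in $\R^3$ is
\begin{align*}
H_N={}&-\frac1M\sum_{i=1}^N\Delta_{x_i}-\sum_{j=1}^{zN}\Delta_{y_j}
-\sum_{i,j}\frac z{|x_i-y_j|}\\
&+\sum_{i<j}\frac{z^2}{|x_i-x_j|}+\sum_{i<j}\frac1{|y_i-y_j|}\,.
\end{align*}
Let $E(N)$ be the infimum of its spectrum. Moving clusters apart shows that $E$
is subadditive. Thus
\[
e_\infty=\lim_{N\to\infty}E(N)/N=\inf_NE(N)/N
\]
exists, and it is finite by the stability of matter. We set
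\begin{gather*}
c_F=\tfrac35(3\pi^2)^{2/3},\qquad
A=2^{1/4}\int_{\R^3}\Big(p^2+\frac1{2p^2}-\sqrt{p^4+1}\Big)
\frac{dp}{(2\pi)^3}\,,\\
w(\rho)=c_F\rho^{5/3}-AM^{1/4}(4\pi z\rho)^{5/4}.
\end{gather*}
This is the sum of the Fermi and Foldy energies at electron density $\rho$. Let
$\rho_0$ be the minimizer of $w(\rho)/\rho$, and define $\sigma>0$ and $R_N$ by
\[
\sigma=\frac1{\sqrt{Mz}}\int_0^{\rho_0}
\Big(\frac{w(\rho)}\rho-\frac{w(\rho_0)}{\rho_0}\Big)^{1/2}d\rho\,,\qquad
\frac{4\pi}3R_N^3\,\rho_0=zN\,.
\]
Our main result is the following.

\begin{theorem}\label{thm:energy}
For every $\delta\in(0,1)$ there is a $\gamma_0>0$, and for every
$\gamma\in(0,\gamma_0]$ a $z_0$, with the following property. If $z\ge z_0$ and
$M=\gamma z^{-5/3}$, then for all sufficiently large $N$
\[
\big|E(N)-e_\infty N-4\pi\sigma R_N^2\big|\le\delta\,\sigma R_N^2\,.
\]
\end{theorem}

In particular it takes a macroscopic amount of work to break the system in two.

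\begin{corollary}\label{cor}
Let $z$ and $M$ be as in Theorem \ref{thm:energy}. Then
$2E(N)-E(2N)\ge\sigma R_N^2$ for all sufficiently large $N$.
\end{corollary}

\begin{remark}
The number $e_\infty$ is the exact bulk energy for the given $z$ and $M$. It is
close to $zw(\rho_0)/\rho_0$, but the theorem does not allow one to substitute
this value. We do not prove that $(E(N)-e_\infty N)/N^{2/3}$ converges.
\end{remark}

Finally we describe the size and the shape. Since $H_N$ is translation
invariant, the position of the drop must be allowed to depend on the
configuration.

\begin{theorem}\label{thm:shape}
The numbers $\gamma_0$ and $z_0$ in Theorem \ref{thm:energy} can be chosen such
that the following holds too. Let $\Psi_N$ be normalized, with
$(\Psi_N,H_N\Psi_N)\le E(N)+o(N^{2/3})$. Then for large $N$, with
$|\Psi_N|^2$-probability at least $1-\delta$, there is a ball $\mathcal B$ of
radius $R_N$ such that for all convex sets $\Omega\subset\R^3$
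\[
\Big|\frac{\#\{i:x_i\in\Omega\}}N-\frac{|\Omega\cap\mathcal B|}{|\mathcal B|}\Big|
\le\delta\,,\qquad
\Big|\frac{\#\{j:y_j\in\Omega\}}{zN}-\frac{|\Omega\cap\mathcal B|}{|\mathcal B|}\Big|
\le\delta\,.
\]
\end{theorem}

\begin{remark}
With $\Omega=\mathcal B$ this is the upper bound on the size. It says nothing
about the location of the remaining fraction $\delta$ of the particles.
\end{remark}

\section{Proofs}\label{sec:proofs}

We begin with the corollary. In subsection \ref{ss:main} we derive Theorem
\ref{thm:energy} from a local lower bound, a trial state and a gluing lemma.
These are proved in subsections \ref{ss:lower}, \ref{ss:trial} and
\ref{ss:glue}. Theorem \ref{thm:shape} is proved in subsection \ref{ss:shape}.

\subsection{Proof of Corollary \ref{cor}}

The bulk terms cancel, and $R_{2N}^2=2^{2/3}R_N^2$. It remains to note that
$4\pi(2-2^{2/3})-(2+2^{2/3})>1$. \qed

\subsection{Proof of Theorem \ref{thm:energy}}\label{ss:main}

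\paragraph{Units.}
Define $h$ by $\gamma=(3A/8c_F)h^{10/3}$, and put $\hbar=h^5$, $L=|\log h|$ and
$\ell=hL$. After a change of the units of length and energy the Hamiltonian is
\[
H=-\hbar\sum_i\Delta_{x_i}
-\frac{3A}{8c_F}\Big(\frac\hbar z\Big)^{5/3}\sum_j\Delta_{y_j}
+h^{-4}\sum_{i<j}q_iq_jG(X_i-X_j)\,.
\]
Here $G=(4\pi|x|)^{-1}$, the $X_i$ are the positions of all particles, and
$q_i$ is $\hbar$ for a nucleus and $-\hbar/z$ for an electron. As a function of
the charge density $n$ of one species, $w$ becomes $\frac38An^{5/3}-An^{5/4}$,
and $\rho_0$ corresponds to $n=1$. We put
\[
W(n)=\tfrac A8\big(3n^{5/3}-8n^{5/4}+5n\big)\ge0\,,\qquad\text{so that}\qquad
\sigma=2\int_0^1\sqrt{W(v^2)}\,dv\,.
\]
The only zeros of $W$ are a simple one at $0$ and a double one at $1$. We call
$m=\hbar N=\frac{4\pi}3R_N^3$ the mass, and write $\mu=\inf_NE(N)/\hbar N$ and
$E_s(N)=E(N)-\mu\hbar N\ge0$.

The letter $C$ denotes absolute constants. Constants $C_*$ may also depend on
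auxiliary parameters already chosen, all of which are fixed before $h$ and $z$.
By $\eps$ we denote quantities which tend to zero when first $z\to\infty$ and
then $h\to0$, uniformly in the state and in the particle numbers. We always
take $h$ small and then $z$ large.

A \emph{state} is a density matrix on the Fock space of both species. We
require that it commutes with the electron number and lives in a bounded
region, and that powers of the particle number, also when multiplied by the
kinetic energy, have finite expectation. Expectations in a state are written
$\av\cdot$. Averages over outcomes of measurements and other random choices are
written $\EE$.

\paragraph{The local energy.}
Let $a(x)$ be the boson field, normalized by $[a(x),a^*(y)]=\hbar\delta(x-y)$.
Expressions like $|a|^2$ and $|\nabla a|^2$ are normal ordered. Let
$r=\hbar\sum\delta_{x_i}=|a|^2$, $r_e=(\hbar/z)\sum\delta_{y_j}$ and
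$\nu=r-r_e$. Let $t_e\ge0$ be the kinetic energy density of the electrons. With
$Q_x$ the cube of side $\ell$ centered at $x$, put
\[
n(x)=\ell^{-3}r(Q_x)\,,\qquad a_\ell(x)=\ell^{-3}\int_{Q_x}a\,,\qquad
s(x)=1\{n(x)>1/4\}\,.
\]
For $0<t<1$ we have
\begin{equation}\label{ns}
n\le2s+CW(n)\,,\qquad|n-s|\le4tn+CW(n)/t\,.
\end{equation}
For $\omega\ge1$ let $Y_\omega=e^{-\omega|x|}G$, $u_\omega=Y_\omega*\nu$ and
$F_\omega=-\nabla(G-Y_\omega)*\nu$. Then
\begin{equation}\label{fields}
\nabla G*\nu=\nabla u_\omega-F_\omega\,,\qquad\dv F_\omega=\omega^2u_\omega\,,
\qquad\nu=-\Delta u_\omega+\dv F_\omega\,.
\end{equation}
We put $\cD_\omega=\frac12h^{-4}(|F_\omega|^2+\omega^2u_\omega^2)$. For a test
function $f$, \eqref{fields} gives
\begin{equation}\label{charge}
|\nu(f)|\le Ch^2\big(\|\nabla f\|_2+\|\Delta f\|_2\big)
\Big(\int\cD_{1/\ell}\Big)^{1/2}.
\end{equation}
We write $G(f,g)=\iint f(x)G(x-y)g(y)$, and likewise for other kernels. Let
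$j_t$ be a smooth radial approximate identity. If $\phi$ and its first two
derivatives are bounded, define
\begin{align*}
\cV(\phi)&=\tfrac12h^{-4}\Big\langle\lim_{t\to0}\Big(
\int\phi\,|\nabla G*\nu*j_t|^2-G(j_t,j_t)\sum_iq_i^2\phi(X_i)\Big)\Big\rangle\,,\\
\cE(\phi)&=\int\phi\,\av{|\nabla a|^2+t_e-\mu r-h\nu}+\cV(\phi)\,.
\end{align*}
The limit exists by \eqref{split} below. The functional $\cE$ is linear in
$\phi$, and $\cE(1)=\av H-\mu m$ for neutral states. The term $-h\nu$ serves to
give free electrons a positive energy. We use the two nonnegative densities
\begin{align*}
\fa&=\av{|\nabla a|^2+t_e+\cD_{1/\ell}+\cD_{1/h}+n+n^{5/3}+hr_e}\,,\\
\fe&=\av{|\nabla a_\ell|^2+W(n)+\cD_{1/\ell}}+h\,\fa\,.
\end{align*}
A \emph{weight} is a bounded function $\phi>0$ with
$|\nabla\phi|+|\nabla^2\phi|\le C_*\phi$.

The proofs of the next three lemmas are postponed. They use only that
$|\mu+5A/8|\le\eps$, and so they hold also with $-5A/8$ in place of $\mu$. From
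this we shall verify the bound on $\mu$ below.

\begin{lemma}\label{lem:lower}
For every state and every weight $\phi$,
\[
\int\phi\,\fe\le(1+\eps)\cE(\phi)+\eps\int\phi\av n\,,\qquad
\int\phi\,\fa\le C\cE(\phi)+C\int\phi\av n\,.
\]
\end{lemma}

Applied to $2k\phi\pm f$, with $k\le C_*$, the first inequality shows that
\begin{equation}\label{dom}
|\cE(f)|\le2k\,\cE(\phi)+\eps\int\phi\av n\qquad\text{if }\ |f|\le k\phi,\ \
|\nabla f|+|\nabla^2f|\le C_*\phi\,.
\end{equation}

\begin{lemma}\label{lem:trial}
Let $v\in C_0^\infty$, $0\le v\le1$, $\|v\|_{C^2}\le C_*$, and let $\Omega_v$
be the unit neighborhood of its support. There is a state in $\Omega_v$ with
$\av r\ge v^2$ and $\av{(\sqrt n-v)^2}\le\eps$, such that for
$\|f\|_{C^2}\le C_*$
\[
\Big|\cE(f)-\int f\big(|\nabla v|^2+W(v^2)\big)\Big|\le\eps|\Omega_v|\,.
\]
\end{lemma}

A \emph{cell} $c$ is a cube of the lattice $D\Z^3$, with center $x_c$. Fix a
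smooth partition of unity $\theta_c$, consisting of translates of one function,
with $\theta_c$ supported within distance $1$ of $c$. Put
$\tau_c(x)=(1+|x-x_c|^2)^{-3}$. For a union $U$ of cells, $\partial U$ is the
set of cells in $U$ which touch a cell outside $U$. To a state we associate the
numbers
\begin{equation}\label{cost}
e_c=\cE(\theta_c)\,,\qquad
k_c=\eta D^2+\frac{C_1}D\int_c\av{1-s}+C_2\,\cE(\tau_c)\,.
\end{equation}
By Lemma \ref{lem:lower} and \eqref{ns}, $\cE(\tau_c)\ge-\eps$. Hence $k_c\ge0$.

\begin{lemma}\label{lem:glue}
There is an absolute constant $C_1$, and for every $\eta>0$ there are $D$ and
$C_2$, such that the following holds. Let $U_0,\dots,U_J$ be a partition of
$\R^3$ into unions of cells, all bounded except $U_0$. Let
$\varrho_0,\dots,\varrho_J$ be states. Then there is a state with
\[
\cE(1)\le\sum_i\Big(\sum_{c\subset U_i}e_c(\varrho_i)
+\sum_{c\in\partial U_i}k_c(\varrho_i)\Big).
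\]
It lives within distance $1$ of the union of $U_0^c$ and the support of
$\varrho_0$. On $U_i\setminus\partial U_i$ it has the same density $\av r$ as
$\varrho_i$.
\end{lemma}

We first relate the field $a$ to the positions of the nuclei. Given
$\delta>0$, fix a smooth $\Upsilon$ with $\Upsilon(0)=0$ and $\Upsilon(1)=1$,
whose derivative has compact support in $(0,1)$ and satisfies
$0\le(1-\delta)\sigma\Upsilon'(v)\le2\sqrt{W(v^2)}$. Put
$\bar s=j_1*\Upsilon(\sqrt n)$, where $j_1$ is supported in the unit ball.

\begin{lemma}\label{lem:pos}
In every state the following hold.
\begin{itemize}
\item[(a)] For $\alpha\in\mathbb C$, \
$\av{(\sqrt{n(x)}-|\alpha|)^2}\le\ell^{-3}\int_{Q_x}\av{|a-\alpha|^2}+h|\alpha|$.
\item[(b)] Let $\Omega$ be a cube of side $R\ge1$, and $\Omega^+$ the
concentric cube of side $R+10$. Then
\[
\iint_{\Omega^2}\av{|a(x)-a(y)|^2}\le CR^5\int_{\Omega^+}\fe\,,\qquad
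\iint_{\Omega^2}\av{|s(x)-s(y)|}\le CR^4\int_{\Omega^+}\fe\,.
\]
\item[(c)] For every weight, \
$(1-\delta)\sigma\int\phi\av{|\nabla\bar s|}\le(1+\eps)\cE(\phi)+\eps\int\phi\av n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N_1$ be the number of nuclei in $Q_x$. The operator
$b=(\hbar\ell^3)^{-1/2}\int_{Q_x}a$ lowers $N_1$ by one, and $b^*b\le N_1$. The
Schwarz inequality between adjacent sectors gives
$2|\av b|\le\av{\sqrt{N_1}+\sqrt{N_1+1}}$. Since $\hbar/\ell^3\le h^2$, (a)
follows on expanding the squares.

Let $N_2$ be the number in a disjoint cube $Q_{x+p}$. The operator
$\hbar^{-1}\int_{Q_x}a^*(y)a(y+p)dy$ moves one particle, and its norm on the
sector $(N_1,N_2)$ is at most $\sqrt{(N_1+1)N_2}$. The same argument, at fixed
$N_1+N_2$, gives for $t>0$
\begin{equation}\label{diff}
\big\langle1\{n+n'\ge t\}(\sqrt n-\sqrt{n'})^2\big\rangle
\le\ell^{-3}\!\int_{Q_x}\!\av{|a(y)-a(y+p)|^2}dy+\frac{Ch}{\sqrt t}\av{n+n'}\,,
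\end{equation}
where $n=n(x)$ and $n'=n(x+p)$. By Poincar\'e's inequality, replacing $a$ by
$a_\ell$ costs $C\ell^2|\nabla a|^2$ after integration. This gives the first
bound in (b). If $s(x)\ne s(x+p)$, then $n+n'\ge1/4$ and
$W(n)+W(n')+(\sqrt n-\sqrt{n'})^2\ge1/C$. For unit vectors $p$ we can therefore
bound the integral of $\av{|s(x)-s(x+p)|}$ by that of $C\fe$. The second bound
follows on writing $y-x$ as a sum of at most $CR$ unit vectors.

For (c) let $\nabla'$ be the vector of difference quotients with step
$h^{1/4}$. Take $t$ so small that $\Upsilon(\sqrt t)=0$, and let $g$ be
$\nabla'\sqrt n$ with each component multiplied by the indicator in
\eqref{diff}. By Taylor's formula
\[
(1-\delta)\sigma|\nabla'\Upsilon(\sqrt n)|\le2\sqrt{W(n)}\,|g|+\eps|g|^2
\le W(n)+(1+\eps)|g|^2.
\]
By \eqref{diff},
$\int\phi\av{|g|^2}\le\int\phi(\av{|\nabla a_\ell|^2}+\eps\fa)$. Moreover
$|\nabla\bar s-\nabla'\bar s|$ is bounded by $\eps$ times the integral of $n$
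over a ball of radius $2$. Convolution with $j_1$ replaces the weight $\phi$ by
$j_1*\phi$, so Lemma \ref{lem:lower} gives (c) with $\cE(j_1*\phi)$ on the
right. To remove this difference we let the radius of the mollifier in the
definition of $\bar s$ tend to zero with $h$, as $1/L$, and from now on $j_1$
denotes this mollifier. The error just mentioned is then at most
$C_*h^{1/4}L^5=\eps$ times the same integral, and $j_1*\phi\le(1+\eps)\phi$.
\end{proof}

Next we remove excess charge. Consider a state in a ball of radius $R\ge1$.
Lemma \ref{lem:lower}, \eqref{ns} and \eqref{charge} give
\begin{equation}\label{ball}
\int\fe\le3\cE(1)_++\eps R^3,\qquad\av{|\nu(1)|}\le\eps\big(R^2+\cE(1)_+\big).
\end{equation}
A sector with $N$ nuclei and $N_e$ electrons can be completed, by particles far
away, to a neutral system with $N'=\max(N,\lceil N_e/z\rceil)$ nuclei. Thus
$H\ge E(N')$ and $0\le\hbar(N'-N)\le|\nu(1)|+1$.

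We now verify that $|\mu+5A/8|\le\eps$, using the lemmas with $-5A/8$ in place
of $\mu$. Lemma \ref{lem:lower} with $\phi=1$ gives $\mu\ge-5A/8-\eps$. The
opposite bound follows from $H\ge\mu\hbar N'$, \eqref{ball} and Lemma
\ref{lem:trial}, with $v$ the smoothed indicator of a large ball. Returning to
the true $\mu$, we have for every state in a ball of radius $R$
\begin{equation}\label{neutral}
0\le\av{E_s(N')}\le\cE(1)+\eps\big(R^2+\cE(1)_+\big)+C\,.
\end{equation}

\paragraph{Filling a region with copies.}
Let $(\varrho,\cA)$ be a random state together with a random finite set of
cells. We assume that the pair takes finitely many values and that
$\EE\#\cA>0$. Let $m_c=\min(\av{r(c)},D^3)$. We denote by $\bar e$, $\bar k$,
$\bar m$ the expected sums of $e_c$, $k_c$, $m_c$ over $\cA$, and by
$\bar k_\partial$, $\bar p$ the expected sums of $k_c$, $1$ over $\partial\cA$,
all divided by $\EE\#\cA$.

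\begin{lemma}\label{lem:fill}
Let $\Omega$ be a finite union of cells and $\varrho_0$ a state. There is a
state, living within distance $1$ of $\Omega$ and the support of $\varrho_0$,
with
\[
\cE(1)\le\sum_{c\not\subset\Omega}e_c(\varrho_0)
+\sum_{c\in\partial(\Omega^c)}k_c(\varrho_0)
+(\bar e+\bar k_\partial+26\bar p\bar k)\,\#\Omega+\bar k\,\#\partial\Omega
\]
and mean mass at least $(\bar m-27D^3\bar p)\#\Omega-D^3\#\partial\Omega$.
Moreover,
\begin{equation}\label{bulk}
\bar e+\bar k_\partial+26\,\bar p\,\bar k\ge0\,.
\end{equation}
\end{lemma}

\begin{proof}
Take $J$ lattice translations, including all those which can move a cell of
$\cA$ into $\Omega$. Draw independent copies of $(\varrho,\cA)$, each moved by
one of these chosen uniformly. Let $U_i$ consist of the cells of $\Omega$ first
covered by the $i$th copy, and apply Lemma \ref{lem:glue} with $U_0=\Omega^c$.

A copy covers a given $c\subset\Omega$ with probability $p=\EE\#\cA/J$. The
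expected values of $e_c$, $k_c$, $m_c$ in the first copy which covers $c$ are
$\bar e$, $\bar k$, $\bar m$. If $c\in\partial U_i$, then
$c\in\partial\Omega$, or $c$ comes from $\partial\cA$, or one of its $26$
neighbors $c'$ was covered earlier. A copy covers $c'$ but not $c$ with
probability at most $\bar pp$. So $c'$ is covered earlier with probability at
most $\bar p$, and this event is independent of the copy which first covers
$c$. Averaging the glued states proves the first two claims. For \eqref{bulk},
let $\varrho_0$ be the vacuum and $\Omega$ a large cube, and use
\eqref{neutral}.
\end{proof}

\paragraph{Locating the surface.}
Given $\delta$, we choose in this order a large $P$, a small
$\eta\le\delta^2/2$, the numbers $D$ and $C_2$ of Lemma \ref{lem:glue}, and a
large multiple $B$ of $D$. A \emph{block} $b$ is a cube of the lattice $B\Z^3$,
and $s_b$ is the average of $s$ over $b$. Fix a Lipschitz function $\vartheta$
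which is $0$ on $[0,\frac13]$ and $\frac\pi2$ on $[\frac23,1]$. Given the
positions of the particles, we label the blocks independently, \emph{gas} with
probability $\cos^2\vartheta(s_b)$ and otherwise \emph{liquid}.

Two gas blocks are linked if their distance is at most $P^2B$. Each block is
also independently declared a \emph{seed} with probability $\lambda$. Let
$\cG_\lambda$ be the union of the infinite cluster of gas blocks and of the
clusters which contain a seed. Let $\cL_\lambda$ be its complement, and $\cF$
the set of faces of blocks between the two. For small $\lambda$ most small
bubbles are thus counted as part of $\cL$. This is necessary, since detecting
all of them would cost an energy proportional to the volume. We set $K=1$ on
$\cG$ and
\[
K(x)=\min\Big\{1,\,64\sum_{\sF\in\cF}\Big(1+\frac{|x-x_\sF|}{PB}\Big)^{-6}\Big\}
\quad\text{on }\cL\,,
\]
where $x_\sF$ is the center of $\sF$. Then $|\nabla K|\le6K/PB$. The function
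$\phi=\sum_cK(x_c)\theta_c$ is a weight, and $|\phi/K-1|\le\delta$. Let
$\cA=\{c:K(x_c)<t\}$, with $t$ uniformly distributed in $(0,1)$.

We fix the seeds and measure $\cG$. This means that we multiply the wave
functions by the square root of the probability of $\cG$ given the positions,
and normalize. The result is a random state $\varrho$, in which the positions
have their conditional law given $\cG$. In the next lemma $\cE$, $\fe$ and
$\av\cdot$ refer to $\varrho$.

\begin{lemma}\label{lem:surface}
Take a sequence of states with $N$ nuclei and $zN$ electrons, $N\to\infty$, and
put $\cE_0=\av H-\mu m$ before the measurement. Let
$\lambda=\lambda_N\in\{1,\frac12,\frac14,\dots\}$ satisfy
$\lambda^{-1/3}\cE_0=o(m)$. Then for large $N$
\begin{gather}
\EE\,\cE(\phi)\le(1+\delta)(\cE_0+\lambda m)\,,\qquad
\EE\av{\|n-1_\cL\|_1}\le\eta m\,,\label{main}\\
\bar k\le C\eta D^2,\quad\bar m\ge(1-C\eta)D^3,\quad
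\max(\bar e,\bar k_\partial,\bar p)\le C_*(\lambda+\cE_0/m)\,.\label{good}
\end{gather}
\end{lemma}

\begin{proof}
In $\varrho$ we have $s_b\le\frac23$ for the blocks of $\cG$, and
$s_b\ge\frac13$ for the other blocks within distance $P^2B$ of $\cG$. Hence
$|s_b-1_\cL|\le3s_b(1-s_b)$ for all these blocks, and
$\iint_{b\times b'}|s(x)-s(y)|\ge B^6/9$ if $b$ and $b'$ share a face in $\cF$.
The integral of $K$ over the remaining blocks is at most $CB^3\#\cF$. Lemma
\ref{lem:pos}(b) therefore gives
\begin{equation}\label{peierls}
B^2\#\cF+\frac1{P^3B}\int_\cL K+\frac1B\int K\av{|s-1_\cL|}\le C\int K\fe\,.
\end{equation}
By \eqref{ns} it follows that $\int K\av n\le C_*\int K\fe$. So Lemma
\ref{lem:lower} yields
\begin{equation}\label{absorb}
\int K\fe\le3\,\cE(\phi)\,,\qquad\int K\av n\le C_*\cE(\phi)\,.
\end{equation}

We estimate the cost of the measurement. Call a block inspected if it is a seed
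or lies within distance $P^2B$ of $\cG$. The multiplier $M_\cG$ is a product of
factors $\cos\vartheta(s_b)$ or $\sin\vartheta(s_b)$, one for each inspected
block. Whether $b$ is inspected does not depend on its own label. Therefore
$\sum_\cG(\partial M_\cG/\partial\vartheta(s_b))^2$ is the probability, given
the positions, that $b$ is inspected. Also $|\nabla_{x_i}s_b|\le C\ell^2$, and
this gradient vanishes unless $x_i$ is within distance $\ell$ of $b$. The IMS
localization formula and \eqref{absorb} give
\begin{equation}\label{ims}
\EE\,\cE(1)\le\cE_0+\eps\min\big\{m,\ \lambda m+\EE\,\cE(\phi)\big\}\,.
\end{equation}
In particular $\EE\int\fe\le\eps m+o(m)$.

Put $d_\lambda=\EE\av{\|n-1_{\cL_\lambda}\|_1}$, and assume for the moment that
$d_\lambda\le\eta m$. A cell belongs to $\cA$ with probability $1-K(x_c)$. By
\eqref{peierls} we get $D^3\EE\#\cA\ge m/2$. Since $1-s\le\frac43|n-1|$, the
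first two bounds of \eqref{good} follow; for the last term of $k_c$ we use
\eqref{dom} with the weight $1$.

A cell $c\subset\cL$ belongs to $\partial\cA$ with probability at most
$CDK(x_c)/PB$, and $\sum_{c\subset\cL}K(x_c)\tau_c\le C\phi$. Thus \eqref{dom},
\eqref{peierls} and \eqref{absorb} give
\begin{equation}\label{cutcost}
(\bar k_\partial+26\bar p\bar k)\,\EE\#\cA
\le C\Big(\eta P^2+\frac1P+\frac{C_2D}B\Big)\EE\,\cE(\phi)
\le\frac\delta4\,\EE\,\cE(\phi)
\end{equation}
by the choice of the parameters. On the other hand
$\bar e\,\EE\#\cA=\EE\,\cE(1)-\EE\,\cE(\phi)$. Now \eqref{bulk} and \eqref{ims}
give the first bound in \eqref{main}. The rest of \eqref{good} follows from it
and \eqref{cutcost}, since $\bar k\ge\eta D^2/2$.

It remains to show $d_\lambda\le\eta m$, which we do by successively halving
$\lambda$. For $\lambda=1$ the set $\cL$ is the union of the liquid blocks, and
$d_1\le\eps m+o(m)$ by \eqref{ns} and Lemma \ref{lem:pos}(b). Couple the seeds
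monotonically in $\lambda$. A finite cluster of $k$ blocks has at least
$k^{2/3}$ boundary faces. Given that it lies in $\cG_\lambda$, the probability
that it does not lie in $\cG_{\lambda/2}$ is at most $e^{-k\lambda/2}$. As
$k^{1/3}e^{-k\lambda/2}\le C\lambda^{-1/3}$, we find, as long as
$d_\lambda\le\eta m$,
\[
d_{\lambda/2}-d_\lambda\le CB^3\lambda^{-1/3}\EE\#\cF
\le CB\lambda^{-1/3}(\cE_0+\eps\lambda m)\,.
\]
Here we used that the preceding argument gives \eqref{main} with
$\eps\lambda m$ in place of $\lambda m$. The sum of these increments down to
$\lambda_N$ is $\eps m+o(m)$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:energy}.}
We prove the bounds with errors that tend to zero with $\delta$, which
suffices.

We start with the upper bound. Choose a smooth $v_0:\R\to[0,1]$, equal to $1$
for $t\le0$ and to $0$ for large $t$, with
$\int(v_0'^2+W(v_0^2))\le(1+\delta)\sigma$. Let $\varrho_0$ be the state of
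Lemma \ref{lem:trial} for the spherical shell
$v(x)=v_0(|x|-R)\,v_0(R-2R_0-|x|)$. Let $\Omega$ consist of the cells with
$|x_c|\le R-R_0$. If the constant $R_0$ is large enough, then for large $R$
\[
\sum_{c\not\subset\Omega}e_c(\varrho_0)\le(1+2\delta)4\pi\sigma R^2,\qquad
\sum_{c\in\partial(\Omega^c)}k_c(\varrho_0)\le C\eta R^2.
\]
By the definition of $\mu$ there are states with $\cE_0=o(m)$. We apply Lemma
\ref{lem:surface} to them, with $\lambda\to0$ slowly, and keep $R$ fixed. Then
\eqref{good} and Lemma \ref{lem:fill} produce a state in a ball of radius
$R+C_*$ with
\[
\cE(1)\le(1+C\delta)4\pi\sigma R^2,\qquad\av{r(1)}\ge(1-C\delta)m_R\,,\qquad
m_R=\tfrac{4\pi}3R^3.
\]
By \eqref{ball} and \eqref{ns} also $\av{(r(1)-m_R)_+}\le\delta m_R$, and hence
$\av{|\hbar N'-m_R|}\le C\delta m_R$. Since $E_s\ge0$, Markov's inequality and
\eqref{neutral} give an integer $N'$ with
\[
|\hbar N'-m_R|\le\sqrt\delta\,m_R\,,\qquad
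E_s(N')\le(1+C\sqrt\delta)4\pi\sigma R^2.
\]
Given $N$, take $(1+\sqrt\delta)m_R=\hbar N$. Then $0\le N-N'\le2\sqrt\delta N$
and $E_s(N)\le E_s(N')+E_s(N-N')$. We iterate until the remainder is bounded,
and obtain
\begin{equation}\label{upper}
E_s(N)\le(1+C\delta^{1/3})4\pi\sigma R_N^2+O(1)\,.
\end{equation}

For the lower bound take states with $\cE_0=E_s(N)+o(m^{2/3})$. By
\eqref{upper}, Lemma \ref{lem:surface} applies with $\lambda$ of order
$m^{-1/2}$. The function $f=K\bar s+1-K$ has values in $[0,1]$ and compact
support. We have $|\Upsilon(\sqrt n)-s|\le C_\delta W(n)$, and $\nabla K$
vanishes within distance $B$ of $\cG$. So \eqref{peierls} and \eqref{absorb}
give
\[
\int|\nabla K|\av{1-\bar s}\le\Big(\frac CP+\frac{C_\delta}B\Big)\cE(\phi)
\le\delta\,\cE(\phi)\,,\qquad\av{\|f-1_\cL\|_1}\le C_*\cE(\phi)\,.
\]
With Lemma \ref{lem:pos}(c) and \eqref{main} we conclude that
\[
\sigma\,\EE\av{\|\nabla f\|_1}\le(1+C\delta)E_s(N)+o(m^{2/3})\,.
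\]
On an event of probability at least $1-\delta$ we have
$\|n-1_\cL\|_1\le\delta m$ and $\|f-1_\cL\|_1\le\delta^2m$. On this event the
coarea formula provides a set $\cL'=\{f>t\}$, with $\delta<t<1-\delta$, whose
perimeter is at most $(1+C\delta)\|\nabla f\|_1$. Thus
\begin{equation}\label{per}
\|n-1_{\cL'}\|_1\le2\delta m\,,\qquad
\sigma\,\EE\av{\Per\cL'}\le(1+C\delta)E_s(N)+o(m^{2/3})\,,
\end{equation}
where the expectation is restricted to the event. The isoperimetric inequality
gives $\Per\cL'\ge(1-C\delta)4\pi R_N^2$, and the lower bound follows. \qed

\subsection{Proof of Lemma \ref{lem:lower}}\label{ss:lower}

In this subsection and the next, $\eta$ is a new small parameter. An error
$C\eta+\eps$ which holds for every fixed $\eta$ may be replaced by $\eps$.

Let $\psi=\sqrt\phi$, $\omega\in\{1/\ell,1/h\}$, $u=u_\omega$ and $F=F_\omega$.
By \eqref{fields},
\begin{equation}\label{psinu}
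\psi\nu=(-\Delta+\omega^2)(\psi u)+g\,,\qquad
g=2\dv(u\nabla\psi)-u\Delta\psi\,.
\end{equation}
For smooth $\nu$, integration by parts gives
\begin{equation}\label{split}
\begin{split}
\int\phi|\nabla G*\nu|^2={}&Y_\omega(\psi\nu,\psi\nu)
+\int\phi\,(|F|^2+\omega^2u^2)\\
&+2\int u\nabla\phi\cdot F+\int(\psi\Delta\psi+2|\nabla\psi|^2)u^2-Y_\omega(g,g)\,.
\end{split}
\end{equation}
The second line is bounded in absolute value by
$C_*\omega^{-1}\int\phi(|F|^2+\omega^2u^2)$. For point charges only the first
term diverges, and $(G-Y_\omega)(0)=\omega/4\pi$. So the limit defining $\cV$
exists for weights, and then by linearity in general. We obtain
\begin{equation}\label{Vlow}
\cV(\phi)\ge\mathcal Y+\int\phi\,\av{(1-\eps)\cD_\omega-h\omega(r+r_e/z)}\,,
\end{equation}
where
$\mathcal Y=h^{-4}\av{\sum_{i<j}q_iq_j\psi(X_i)\psi(X_j)Y_\omega(X_i-X_j)}$. We
shall show that, for $t\in\{\frac12,1\}$,
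\begin{align}
\int\phi\av{t_e}&\ge\int\phi\,\big(\tfrac38A\av{n^{5/3}}-\eps\fa\big)\,,
\label{fermi}\\
t\int\phi\av{|\nabla a|^2}+\mathcal Y&\ge
\int\phi\,\big(\av{t|\nabla a_\ell|^2-At^{-1/4}n^{5/4}}-\eps\fa\big)\,.
\label{foldy}
\end{align}
Take first $t=\frac12$, use \eqref{fermi} for half of $t_e$, and average over
the two values of $\omega$. This gives the second inequality of the lemma. With
$t=1$ and $\omega=1/\ell$ we get $\cE(\phi)\ge\int\phi(\fe-\eps\fa)$, and hence
the first.

\paragraph{Proof of \eqref{fermi}.}
Let $Q_x'$ be the cube of side $(1+\eta)\ell$ around $x$, and
$n_e'=r_e(Q_x')/|Q_x'|$. By Weyl's law for the Neumann eigenvalues of a cube,
the average of $t_e$ over $Q_x'$ is at least
$(1-\eta)\frac38A\,n_e'^{5/3}-\eps hn_e'$. We test
$\nu=(-\Delta+\ell^{-2})u_{1/\ell}$ with a cutoff function between $Q_x$ and
$Q_x'$, and find
\[
n(x)\le(1+\eta)^3n_e'+C_*h\Big(\ell^{-3}\int_{Q_x'}\cD_{1/\ell}\Big)^{1/2}.
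\]
We use this where $n\ge\eta^{3/2}$, so that additive constants are bounded by
$C_*n$. Elsewhere $n^{5/3}\le\eta n$. Integration against $\phi(x)$ gives
\eqref{fermi}.

\paragraph{Sliding.}
Let $w\in C_0^\infty$ be supported in the unit cube and have its symmetries,
with $\int w^2=1$ and $0\le w\le1+\eta$. By \cite[Lemma 2.1]{CLY} there is a
constant $C_w$ such that $Y_k-(w*w)Y_{k+C_w}$ is positive definite for all
$k\ge0$. Its value at the origin is $C_w/4\pi$. We use this on the scale $\ell$
for the charges $q_i\psi(X_i)$. The error is at most
$C_*L^{-1}\int\phi\av{r+r_e/z}$. Up to $\eps\int\phi\fa$, the left side of
\eqref{foldy} is then bounded below by $\int\phi(x)\av{H_x}dx$, where $H_x$
acts on the particles in $Q_x$. After scaling $Q_x$ to the unit cube,
\[
H_x=t\cT+\frac{q_0}L\sum_{i<j}e_ie_j\tilde w(X_i)\tilde w(X_j)
Y_{\omega'}(X_i-X_j)\,,\qquad\cT=L^{-5}\dG(-\Delta)\,.
\]
Here $\dG$ is the sum over the nuclei, $\Delta$ is the Neumann Laplacian,
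$q_0=h^2L^{-3}$, $e_i\in\{1,-1/z\}$ and $\omega'=\omega\ell+C_w$. The function
$\tilde w=w\psi/\psi(x)$ satisfies $|\tilde w-w|\le\eps$ and has two
derivatives bounded by $C_*$.

We fix the positions of all electrons and the number $N=n/q_0$ of nuclei in the
cube. If $N=0$, then $H_x\ge0$. Let $N\ge1$. Let $\mathsf P$ be the projection
on constants, $\mathsf Q=1-\mathsf P$ and $N_+=\dG(\mathsf Q)\le L^5\cT$.

\paragraph{Short distances.}
For each electron in the cube let $2r_j$ be the minimum of $1$ and the distance
to the nearest other electron. The balls $B_j=B(y_j,r_j)$ are disjoint. Put
\[
\tilde n=\frac{q_0}z\sum_j\frac{1_{B_j}}{|B_j|}\,,\quad n_e=\int\tilde n\,,\quad
\bar n=n+\|\tilde n\|_{5/3}\,,\quad
\lambda=h^{1/8}\max(\bar n,h^{-7/2})^{-1/2}.
\]
For fermions with two spin states, the sum of the inverse squares of the
nearest neighbor distances is bounded by $C\sum_j(-\Delta_j)$
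\cite[Theorem 5]{LY}. We apply this after smoothly localizing the electrons
near cubes of side one in the unscaled variables. This gives
$\int\phi\av{\bar n^{5/3}}\le C_*\int\phi\fa$. We may therefore neglect terms
of size $\eps(\cT+n+hn_e+\bar n^{5/3})$.

Replace $Y_{\omega'}$ by $k=Y_{\omega'}-Y_{1/\lambda}$, which satisfies
$0\le\hat k(p)\le p^{-2}$ and $k(0)\le1/\lambda$. Of the remainder we need to
keep only the attraction. Since $Y_{1/\lambda}$ is subharmonic away from the
origin, the attractive potential acting on a nucleus is at most a constant
times
\[
Y_{1/\lambda}*\tilde n+\frac{q_0}z\sum_j\frac{1_{B_j}}{|x-y_j|}\,.
\]
By Sobolev's inequality the first term is at most $C\lambda^2\bar n(1-\Delta)$.
For the second we extend functions from the cube to $\R^3$ and use
\[
\int_{B_j}\frac{|f|^2}{|x-y_j|}\le C\int_{B_j}\big(r_j^{-1}|f|^2+|\nabla f|^2\big)\,,
\qquad\|f\|_3^2\le C\|f\|_2\|f\|_{H^1}.
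\]
As $r_j^{-1}=C(z\tilde n/q_0)^{1/3}$ on $B_j$, the second term is at most
$Cz^{-2/3}(1+\bar n^{2/3}-\Delta)$. The sum over the nuclei is negligible,
because $\lambda^2\bar n\le h^{1/4}$ and
$\lambda^2\bar nN\le L^3h^{7/12}\bar n^{5/3}$. So is the self-energy
$Cn_e/z\lambda$ of the electrons for the kernel $k$. If $\bar n>h^{-7/2}$, the
self-energy $Cn/\lambda\le Ch^{11/24}\bar n^{5/3}$ of the nuclei is negligible
too, and the required bound follows from $\hat k\ge0$.

\paragraph{The Bogoliubov bound.}
Now let $\bar n\le h^{-7/2}$, so that $\lambda=h^{15/8}$. The remaining
interaction is
\begin{equation}\label{modes}
\frac{q_0}{2L}\int\hat k(p)\Big(\sum_fX_f^2-\dG(\tilde w^2)\Big)
\frac{dp}{(2\pi)^3}\,.
\end{equation}
Here $f$ runs over $\tilde w\cos px$ and $\tilde w\sin px$, and $X_f$ is
$\dG(f)$ minus a real number determined by the electrons. Put
$b=\dG(\mathsf Pf\mathsf Q)$, $\Pi=i(b^*-b)$ and
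$\mathcal O(g)=\dG(\mathsf Qg\mathsf P+\mathsf Pg\mathsf Q)$. One computes
\begin{gather*}
i[\Pi,b+b^*]=2[b,b^*]\,,\qquad
i[\Pi,X_f]=2[b,b^*]+\mathcal O\big(f^2-2f{\textstyle\int}f\big)\,,\\
(b+b^*)^2+\Pi^2=4b^*b+2[b,b^*]\,,\qquad[b,b^*]\ge N\|\mathsf Qf\|^2-CN_+\,.
\end{gather*}
For $y\ge0$ let $\alpha=\sqrt{y/(1+y)}$ and $\beta=2\sqrt{y^2+y}-2y$. We add
the uncertainty inequality $X^2+\alpha^2\Pi^2\ge\alpha\,i[\Pi,X]$ for $X=X_f$
to $y$ times the one for $X=b+b^*$. The result is
\[
X_f^2+4y\,b^*b\ge\beta[b,b^*]+\alpha\,\mathcal O\big(f^2-2f{\textstyle\int}f\big)\,.
\]
Let $\hat w(p)=|\int\tilde we^{ipx}|\le C_*(1+|p|)^{-2}$. We have
$\pm\mathcal O(g)\le\|g\|_\infty(hN+N_+/h)$ and
$\dG(\tilde w^2)\le N\int\tilde w^2+\mathcal O(\tilde w^2)+CN_+$. Hence the
bracket in \eqref{modes} is at least
\[
-4y\sum_fb^*b-(1-\beta)N\!\int\!\tilde w^2-N\hat w^2-CN_+
-C(1-\alpha+\hat w)\Big(hN+\frac{N_+}h\Big).
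\]
We choose $y=tp^4/2nL^4$ for $|p|\ge\sqrt L$, and $y=0$ otherwise. The
substitution $p\to(2n/t)^{1/4}Lp$ shows that the second term contributes at
least $-(1+\eps)At^{-1/4}n^{5/4}-Cn/\sqrt L$ to \eqref{modes}. The last three
contribute at most $C_*n/L+C_*h^{1/8}(n+N_+)$ in absolute value, since
$q_0/\lambda\le h^{1/8}$ and $n^{1/4}\le h^{-7/8}$.

For the first term we use $b^*b\le N\dG(|\mathsf Qf\rangle\langle\mathsf Qf|)$.
Its contribution is at least $-tL^{-5}$ times the second quantization of the
form
\[
g\mapsto\|1\{|p|\ge\sqrt L\}\nabla(\tilde w\mathsf Qg)\|^2.
\]
Let $\xi=\int\nabla g$. We write $\nabla(\tilde w\mathsf Qg)$ as
$\tilde w(\nabla g-\xi)$ plus $\tilde w\xi+\mathsf Qg\,\nabla\tilde w$. The
latter has $H^1(\R^3)$ norm at most $C_*\|\nabla g\|$, so its part with
$|p|\ge\sqrt L$ has norm at most $\eps\|\nabla g\|$. Thus the form is at most
$(1+C\eta+\eps)\|\nabla g\|^2-|\xi|^2$. The second quantization of
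$L^{-5}|\xi|^2$ is $|\nabla a_\ell(x)|^2$. This proves \eqref{foldy}. \qed

\subsection{Proof of Lemma \ref{lem:trial}}\label{ss:trial}

We use the following result \cite[Theorem 3]{LLS}. Every density $\rho\ge0$
with $\sqrt\rho\in H^1$ is the density of a quasi-free electron state with
\begin{equation}\label{lls}
\Big\langle\sum_j-\Delta_j\Big\rangle\le(1+\eta)c_F\int\rho^{5/3}
+\frac C\eta\int|\nabla\sqrt\rho|^2\,,\qquad0<\eta\le1\,.
\end{equation}
For the nuclei we take a Bogoliubov state, as in \cite{S}. Tile space with
cubes $Q$ of side $\ell$, and let $v_Q=\min_Qv$. Let $f_k$ be the real
normalized Dirichlet eigenfunctions of $Q$, with eigenvalues $k^2$ such that
$\eta\le hk\le1/\eta$. We squeeze these modes so that
$\av{a_k^*a_k}=\hbar\sinh^2t_k$ and $\av{a_ka_k}=-\hbar\sinh t_k\cosh t_k$,
with $0\le t_k\le C_*$, and then displace the field by $v$. Then
$0\le\av r-v^2\le C_*h^2$. The electrons are put in the state of \eqref{lls}
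with $\av{r_e}=\av r$.

The direct Coulomb terms cancel, and the exchange term of the electrons is
negative. The terms quartic in $a-v$ are at most $C_*\ell^2$ per unit volume.
By Wick's rule the rest of the energy of the nuclei is
\[
\int|\nabla v|^2+\hbar\sum_{Q,k}\Big(k^2\sinh^2t_k
+h^{-4}G(vf_k,vf_k)(\sinh^2t_k-\sinh t_k\cosh t_k)\Big).
\]
Dirichlet's principle, with a multiple of $f_k$ as trial potential, gives
$G(vf_k,vf_k)\ge v_Q^2/k^2$. We insert this and minimize over $t_k$. The
summand becomes
\[
\tfrac12\Big(\sqrt{k^4+2h^{-4}v_Q^2}-k^2-h^{-4}v_Q^2k^{-2}\Big).
\]
The sum over $k$ is a Riemann sum of mesh $\pi/L$ in the variable $hk$.
Multiplied by $\hbar$, it is at most $(-Av_Q^{5/2}+C\eta+\eps)|Q|$. The
gradient term of \eqref{lls} carries a factor $z^{-2/3}$. Hence
\[
\cE(1)\le\int\big(|\nabla v|^2+W(v^2)\big)+\eps|\Omega_v|\,.
\]
Lemma \ref{lem:pos}(a) gives $\av{(\sqrt n-v)^2}\le\eps$. Since $\av a=v$, it
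follows that $\fe\ge|\nabla v|^2+W(v^2)-\eps1_{\Omega_v}$. Lemma
\ref{lem:lower} for the weights $C_*\pm f$ now gives the claim. \qed

\subsection{Proof of Lemma \ref{lem:glue}}\label{ss:glue}

Cutting off the wave functions along a face costs an energy comparable to the
surface tension. To do better we align the phases on the two sides and bridge
the cut with a coherent field. The charges created in this way are measured and
screened.

We take $1/d$ to be a large integer, and then $D$ a much larger integer. In
$U_i$ all fields refer to the state $\varrho_i$. A \emph{boundary cell} is a
cell in some $\partial U_i$, and we write $X_c=\cE(\tau_c)$. Lemma
\ref{lem:lower}, \eqref{ns} and \eqref{dom} give
\begin{equation}\label{local}
\begin{gathered}
\int\tau_c\,\fe\le2X_c+\eps\,,\qquad\int\tau_c\,\fa\le C(1+X_c)\,,\\
\int_S\big(\fa+\av{|a|^2}\big)\le C|S^d|+C+C_*X_c\qquad(S\subset c)\,.
\end{gathered}
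\end{equation}
Here $S^d$ is the $d$-neighborhood of $S$. For the last bound one adds to
$\tau_c$ a smooth cutoff function supported in $S^d$.

\paragraph{Step 1: the cut.}
In each boundary cell we make the measurement with multipliers
$\cos\vartheta(s_c)$ and $\sin\vartheta(s_c)$, where $s_c$ is the average of
$s$ over $c$. We call the outcomes gas and liquid. A face between different
sets $U_i$ is \emph{joined} if both of its cells are liquid, and otherwise
\emph{open}. The expected number of open faces is at most
$18\sum_c\av{1-s_c}$. We call a quantity \emph{harmless} if its expectation is
at most
\[
\sum_{\text{boundary cells}}\big(CdD^2+C_dD^{3/2}+C_*X_c\big)
+CD^2\,\EE\#\{\text{open faces}\}\,,
\]
where $C_d$ depends only on $d$. It suffices to construct a state whose energy
exceeds $\sum_i\sum_{c\subset U_i}e_c(\varrho_i)$ by a harmless amount.

The measurements in Steps 1 and 2 do not change the law of the positions. They
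add at most $\eps\sum_{c\in\partial U_i}\tau_c\av{r+hr_e}$ to the kinetic
energy density of $\varrho_i$. For Step 1 this follows from
$|\nabla_{x_i}s_c|\le C\ell^2$. By \eqref{local} the added energy is harmless,
and the mean of $X_c$ changes by at most $\eps(1+X_c)$. We may therefore use
\eqref{local} after these measurements.

Let $\Theta\in C^1(\R)$ be $0$ for $t\le1$, $1$ for $t\ge2$, and cubic in
between. Put
\[
\chi=\prod_{\sF\text{ joined}}\Theta(\dist(\cdot,\sF)/d)
\prod_{\sF\text{ open}}\Theta(\dist(\cdot,\sF))\,,\qquad\psi=\chi^2,\qquad
S=\{\chi<1\}.
\]
Near a joined face, written as $[0,D]^2\times\{0\}$, define
\[
V=\big(1-\Theta(|x_3|/d)\big)\prod_{i=1,2}\Theta(x_i-2)\Theta(D-2-x_i)\,.
\]
This function is supported in the slab $[3,D-3]^2\times[-2d,2d]$, and
$\chi+V=1$ away from the edges of the face. Let $T$ be the union of these
slabs, and $V=0$ elsewhere. By \eqref{local}, the integral of
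$1+\fa+\av{|a|^2}$ over $S$, and hence over $T$, is harmless.

Divide the open and joined faces into unit squares $P$. For each square fix a
function $0\le b_P\le C/d$ of integral one, with smooth square root, supported
above $P$ at distance less than $d/2$. Thus $\chi b_P=0$. We use the seminorm
\[
\|\Phi\|_T^2=\inf_{\Phi=\Phi_0+\Phi_1}\int_T\big(h^{-2}|\Phi_0|^2+|\nabla\Phi_1|^2\big).
\]
For a charge distribution $\rho$ we write $G[\rho]$ for the normal ordered form
of $G(\rho,\rho)$. For point charges this omits the self-interactions.

\paragraph{Step 2: the electric flux.}
Let $u=u_{1/\ell}$ and $F=F_{1/\ell}$. By \eqref{fields} and \eqref{psinu},
\[
\psi\nu=-\Delta(\psi u)+\dv(\psi F+2u\nabla\psi)-\zeta\,,\qquad
\zeta=\nabla\psi\cdot F+u\Delta\psi\,.
\]
For each unit lattice cube $Q$ meeting $S$ we measure $\int_Q\zeta$ with a
Gaussian multiplier. The outcome is $y_Q=\int_Q\zeta+h^3g_Q$, where the $g_Q$
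are standard normal variables independent of each other and of the positions.
We have $\int_Q\zeta=\sum_iq_ik_Q(X_i)$, with
$|\nabla k_Q(x)|\le C_*\ell^{-1}(1+\dist(x,Q))^{-3}$. By the IMS formula the
kinetic energy density of the nuclei increases by
$\frac14h^4\av r\sum_Q|\nabla k_Q|^2$. The corresponding term for the electrons
has an additional negative power of $z$. This proves the claim made in Step 1.

Assign to $Q$ a nearest square $P(Q)$, and put $y=\sum_Qy_Qb_{P(Q)}$ and
$\Phi=G*(\psi\nu+y)$. We claim that
\begin{equation}\label{step2}
\tfrac12h^{-4}\,\EE\av{G[\psi\nu+y]+\tfrac12\|\Phi\|_T^2}
\le\sum_i\EE\,\cV_{\varrho_i}(\psi^21_{U_i})+\text{harmless}\,.
\end{equation}
Solving a Neumann problem in a ball of radius $10$ around $Q$, we find a field
$J_Q$ supported in that ball with
\[
\dv J_Q=b_{P(Q)}\int_Q\zeta-\zeta1_Q\,,\qquad\|J_Q\|_2\le C_*\|\zeta1_Q\|_2\,.
\]
Let $J'=-h^3\sum_Qg_Q\nabla G*b_{P(Q)}$ and $J=J'+\sum_QJ_Q$, so that
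$\dv J=y-\zeta$. Let $Z$ be the divergence free part of
$\psi F+2u\nabla\psi+J$. Then, for smeared charges,
\[
\nabla\Phi-Z=\psi(\nabla u-F)-u\nabla\psi-J\,,
\]
and the two terms on the left are orthogonal. We take the square of the norm.
The cross terms with $J'$ have mean zero, and $\EE\|J'\|^2\le C_*h^6$ per
boundary cell. In the other cross terms containing $\nabla u$ we integrate by
parts. Then every term on the right except $\int\psi^2|\nabla u-F|^2$ is
bounded by $C_*\int(|F|^2+u^2)$ over the boundary cells. By \eqref{local} this
is $h^4$ times a harmless quantity. The self-energies on the two sides agree
when the smearing is removed. This proves \eqref{step2} with $\|Z\|^2$ in place
of $\frac12\|\Phi\|_T^2$. Finally take $\Phi_0=\psi u_{1/h}$. By
\eqref{fields},
\[
\nabla(\Phi-\Phi_0)=Z-\psi F_{1/h}-(u+u_{1/h})\nabla\psi-J\,.
\]
So $h^{-4}(\|\Phi\|_T^2-2\|Z\|^2)$ is at most $C\int_T\cD_{1/h}$ plus a
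harmless quantity, and \eqref{step2} follows.

\paragraph{Step 3: the phases.}
In each cell $c$ with a joined face, choose a ball $B_c$ of radius $d/4$ in
$\{\chi=0\}\setminus T$. We make the coherent state measurement of the average
$\bar a$ of $a$ over $B_c$, and then discard the particles in $B_c$. Let
$\alpha_c=|\alpha_c|e^{i\varphi_c}$ be the outcome, $|\varphi_c|\le\pi$. The
averaged state outside $B_c$ is unchanged, and for $x\notin B_c$
\[
\EE\av{|a(x)-\alpha_c|^2}=\av{|a(x)-\bar a|^2}+\hbar/|B_c|\,.
\]
Since $c$ is liquid, $1-s_c\le3s_c(1-s_c)$. Also
$(\sqrt n-1)^2\le C(W(n)+1-s)$. Parts (a) and (b) of Lemma \ref{lem:pos} and
\eqref{local} therefore bound $\EE(|\alpha_c|-1)^2$ by $C_*X_c+\eps$, and give
\begin{equation}\label{phase}
\EE\int_{c\setminus B_c}\av{|a-e^{i\varphi_c}|^2}\le C_*X_c+\eps\,.
\end{equation}
For each joined face of $c$ let
$g_\sF=(1-\Theta(|x_3|/\sqrt D))\prod_{i=1,2}\Theta(x_i)\Theta(D-x_i)$, and put
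$g_c=1-\prod_\sF(1-g_\sF)$. Then $g_c=1$ on $T\cap c$,
$\int_c|\nabla g_c|^2\le CD^{3/2}$, and $\psi\nabla g_c$ vanishes near the
boundary of $c$. In $c$ we apply the gauge transformation
$a\to e^{-i\varphi_cg_c}a$. It adds
\[
\varphi_c^2|\nabla g_c|^2|a|^2-2\varphi_c\nabla g_c\cdot\im(a^*\nabla a)
\]
to the kinetic energy density. The integral of the first term is harmless by
\eqref{phase}, and so is that of the second over $S$. We may thus insert a
factor $\psi$ in the second. With $a'=a-e^{i\varphi_c}$ we have
\[
\int\psi\nabla g_c\cdot a^*\nabla a
=\int\psi\nabla g_c\cdot a'^*\nabla a
-e^{-i\varphi_c}\int\dv(\psi\nabla g_c)\,a'\,.
\]
By \eqref{phase} and \eqref{local} its mean absolute expectation is at most
$C_*(X_c+\eps)^{1/2}(1+X_c)^{1/2}\le1+C_*X_c$, which is harmless.

From now on $a$ is the transformed field. The left side of \eqref{step2} has
not changed, and $C_*\int_T\av{|a-1|^2}$ is harmless. So is $h^{-4}\cJ$, where
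\[
\cJ=h^4\,\EE\int_T\av{1+|a|^2+|\nabla a|^2}\,.
\]

\paragraph{Step 4: the bridge.}
Let $h'=d/\lceil d/h\rceil$. The functions
$p_j(x)=\prod_{i=1}^3\Theta(2-|x_i-j_i|/h')$, $j\in h'\Z^3$, form a partition
of unity. We consider only those $j$ with $Vp_j\not\equiv0$, and put
$\lambda_j=\Theta(4|j_3|/d)$ in the coordinates of the face. Let
$m_j=\int\chi Vp_j\le Ch^3$. If $m_j>0$, then $\lambda_j=1$, and we let
$f_j=\chi Vp_j/m_j$. Otherwise let $f_j$ be $Vp_j$, normalized to integral one.
On the cubes of the lattice $h'\Z^3$ these functions are polynomials of bounded
degree. Hence $0\le f_j\le Ch^{-3}$ and $|\nabla f_j|\le Ch^{-4}$.

Write $a_j=\int f_ja$. For the $j$ with $\lambda_j>0$ we measure the commuting
observables $\re a_j$ by means of the operators
\[
M_\xi=\prod_j(2\pi h^2)^{-1/4}\exp\big(-(\xi_j-\re a_j)^2/4h^2\big).
\]
The variables $(\xi_j-\re a_j)/h$ are standard normal, and independent of each
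other and of the $\re a_j$. Averaged over the outcome $\xi$, this measurement
acts as the random displacement
\begin{equation}\label{kick}
a\to a+i\kappa\,,\qquad\kappa=\tfrac14h^4\sum_jg_jf_j\,,
\end{equation}
with independent standard normal $g_j$. The terms of $\kappa$ are of order $h$,
and their gradients are of order one. So $\cJ$ grows at most by a factor $C$,
and $C_*\int_T\av{|a-1|^2}$ stays harmless.

Let $[t]=\max(0,\min(t,1))$, with derivative $[t]'$. We define
\[
v=V\sum_jp_j\big(1-\lambda_j+\lambda_j[\xi_j]\big)\,,\qquad
\rho_e=v^2+2\sum_jm_jf_j\,[\xi_j]\,\xi_j\,.
\]
The field $v$ will be added to the nuclei, and the charge density $\rho_e$ to
the electrons. The factors $[\xi_j]$ ensure that $\rho_e\ge0$.

Two systematic errors will appear, namely
\[
\beta_1=\psi\,\EE\kappa^2,\qquad\beta_2=-2h^2\sum_jm_jf_j[\xi_j]'\,,
\]
where the first average is over the $g_j$ only. Both are bounded by $Ch^2$. For
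such a function $\beta$ on $T$ let
$\beta^\circ=\beta-\sum_Pb_P\int_{P\times[-2d,2d]}\beta$. This is neutral in
each box $P\times[-2d,2d]$, so by Poincar\'e's inequality
\begin{equation}\label{bias}
\Big|\int\Phi'\beta^\circ\Big|\le Ch^2|T|^{1/2}\|\Phi'\|_T\ \text{ for all }\Phi',
\qquad G(\beta^\circ,\beta^\circ)\le Ch^4|T|\,.
\end{equation}
Write $y+(\beta_1^\circ-\beta_1)+(\beta_2^\circ-\beta_2)=\sum_Py_Pb_P$, and put
\[
\tilde v=\Big(v^2+\sum_P(y_P)_+b_P\Big)^{1/2},\qquad
\tilde\rho_e=\rho_e+\sum_P(-y_P)_+b_P\,.
\]

We can now define the glued state. Given all outcomes, take the product of the
measured states with an auxiliary state, antisymmetrized for the electrons. The
auxiliary state contains no nuclei. Its electrons are in the quasi-free state
of \eqref{lls} with charge density $\tilde\rho_e/(1-\psi)$. For each species
the new field is $\chi$ times the old one plus $\sqrt{1-\psi}$ times the
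auxiliary one. These fields satisfy the canonical relations, and so define a
state. We displace its boson field by $\tilde v$, and average over all
outcomes. The claims about the support and the density are clear.

\paragraph{Step 5: the Coulomb energy.}
The exchange terms involving auxiliary electrons are nonpositive, since $G$ is
positive definite. Hence the Coulomb energy of the glued state is at most
$\frac12h^{-4}\EE\av{G[\nu_1+\Lambda]}$, evaluated in the measured states,
where
\begin{gather*}
\nu_1=\psi\nu+y+\beta_1^\circ-\beta_1\,,\qquad
\Lambda=\Lambda_0+\Lambda_0^*+\Lambda_1+\beta_2^\circ\,,\\
\Lambda_0=\sum_jm_jf_j[\xi_j](a-a_j)\,,\qquad
\Lambda_1=-2\sum_jm_jf_j\big([\xi_j](\xi_j-\re a_j)-h^2[\xi_j]'\big).
\end{gather*}
Indeed, $\nu_1+\Lambda=|\chi a+\tilde v|^2-\psi r_e-\tilde\rho_e$. Let
$\mathcal N^2=\EE\av{\|\Phi\|_T^2}$ be the quantity in \eqref{step2}, and let
$\Phi'=G*\nu_1$. We estimate the three terms of $G[\nu_1+\Lambda]$ in turn.

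By \eqref{kick}, expectations involving only $\nu_1$ may be computed in the
state before Step 4, with $\nu_1$ replaced by
\[
\psi\nu+y+\beta_1^\circ+\beta_3\,,\qquad
\beta_3=\psi\,(2\kappa\im a+\kappa^2-\EE\kappa^2)\,.
\]
With respect to the $g_j$, the charge $\beta_3$ has mean zero and correlation
length $Ch$. Therefore $\EE\av{G[\beta_3]}\le C\cJ$. Splitting $G*\beta_3$ as
in \eqref{fields} shows that $\|G*\beta_3\|_T^2\le(G-Y_{1/h})(\beta_3,\beta_3)$.
The expectation of this is also at most $C\cJ$, because the kernel is bounded
by $1/h$. With \eqref{bias} we get
\begin{equation}\label{c1}
\begin{gathered}
\EE\av{G[\nu_1]}\le\EE\av{G[\psi\nu+y]}+C\mathcal N\sqrt\cJ+C\cJ\,,\\
\EE\av{\|\Phi'\|_T^2}\le C(\mathcal N^2+\cJ)\,.
\end{gathered}
\end{equation}

Next comes the cross term, the normal ordered form of $\int\Phi'\Lambda$. Each
summand of $\Lambda_0$ has integral zero and is supported in a box of diameter
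$Ch$ in $T$. We let $\Lambda_0$ act on the state vector and apply Poincar\'e's
inequality to both factors. This gives
\begin{equation}\label{c2}
\begin{gathered}
\EE\Big|\Big\langle\int\Phi'\Lambda_0\Big\rangle\Big|
\le C\big(\cJ\,\EE\av{\|\Phi'\|_T^2}\big)^{1/2},\\
\EE\Big\langle G(\Lambda_0^*,\Lambda_0)+h^2\int\Lambda_0^*\Lambda_0\Big\rangle\le C\cJ\,.
\end{gathered}
\end{equation}
The product $\Phi'\Lambda_0$ is already normal ordered. The term with
$\beta_2^\circ$ is covered by \eqref{bias}. For $\Lambda_1$ let
$O=\int f_j\Phi'$, which does not depend on $\xi$. We have
\[
\partial_{\xi_j}(M_\xi OM_\xi)=-\frac1{2h^2}M_\xi\{O,\xi_j-\re a_j\}M_\xi\,.
\]
Multiplying by $[\xi_j]$ and integrating by parts, we see that the symmetrized
product of $\Phi'$ and $\Lambda_1$ has mean exactly zero. It differs from the
normal ordered product by the commutators
$m_j[O,a_j]=-m_j\hbar\int f_j\psi\,(G*f_j)\,a$. Since $G*f_j\le C/h$, their
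sum contributes at most $C\cJ$.

Finally consider $G[\Lambda]$. Given the $\re a_j$, the summands of $\Lambda_1$
are independent, and they have mean zero by Gaussian integration by parts.
Hence $\Lambda'=\Lambda_1+\beta_2^\circ$ satisfies
$\EE\av{G[\Lambda']}\le\EE\av{G(\Lambda',\Lambda')}\le C\cJ$. The terms
$G(\Lambda',\Lambda_0)$ and $G(\Lambda_0^*,\Lambda_0)$ are bounded by
\eqref{c2} and the Schwarz inequality. For the remaining term
$G(\Lambda_0,\Lambda_0)$, let $B_p$ be the Fourier transform of $\Lambda_0$.
Then $[B_p,B_p^*]\le C\hbar|T|$, and
\[
|\av{B_pB_{-p}}|\le(1+h^2p^2)\av{B_{-p}^*B_{-p}}
+\frac{\av{B_p^*B_p}+C\hbar|T|}{1+h^2p^2}\,.
\]
After integration against $p^{-2}$ this is at most $C\cJ$, by \eqref{c2}.

Altogether we have found
\[
\EE\av{G[\nu_1+\Lambda]}\le\EE\av{G[\psi\nu+y]}+\tfrac12\mathcal N^2+C\cJ\,.
\]
By \eqref{step2} the Coulomb energy of the glued state is at most
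$\sum_i\EE\,\cV_{\varrho_i}(\psi^21_{U_i})$ plus a harmless quantity.

\paragraph{Step 6: the kinetic energy.}
Outside $S$ the kinetic energy density has changed only in Steps 1--3. We show
that all of the kinetic energy in $S$ is harmless.

The mean of $y_P^2$ is at most $C_*h^4$ times the sum of $1+X_c$ over nearby
boundary cells. So the charges $y_Pb_P$ cost a harmless amount, namely
$C_*(|y_P|+|y_P|^{5/3})$ each. The density $\rho_e/(1-\psi)$ is supported in
$T$ and bounded by $C(1+\sum_jp_j|\xi_j|)$. Since
$\EE\xi_j^2\le\EE\av{|a_j|^2}+Ch^2$, its contribution to the first term of
\eqref{lls} is harmless. It is a sum of squares of Lipschitz functions whose
Lipschitz constants are at most $(1+|\xi_j|)^{1/2}$ times a function of $h$,
$d$ and $D$. So the second term of \eqref{lls} is harmless for large $z$, and
so is the cost of multiplying the electron fields by $\chi$ and
$\sqrt{1-\psi}$.

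For the nuclei we use
\[
|\nabla(\chi a+v)|^2\le3|\nabla a|^2+3|a\nabla\chi+\nabla V|^2+3|\nabla(v-V)|^2.
\]
The integral of the first term over $S$ is harmless. Within distance $6$ of the
edges of the cells, the second is at most $C_d(1+|a|^2)$, and this region has
volume $CD$ per cell. Elsewhere it is at most $C|a|^2$ near an open face. Near
a joined face it is at most $C_d|a-1|^2$, because $\chi+V=1$ there. All three
contributions are harmless.

On a cube of the lattice $h'\Z^3$, the third term is bounded by the sum of
$Ch^{-2}(\xi_j-\xi_{j'})^2+C_d(\xi_j-1)^2$ over the measured corners $j,j'$.
We have
\[
\EE(\xi_j-\xi_{j'})^2\le\EE\av{|a_j-a_{j'}|^2}+Ch^2,\qquad
\EE(\xi_j-1)^2\le\EE\av{|a_j-1|^2}+Ch^2.
\]
By Poincar\'e's inequality its integral is therefore at most
$Ch^{-4}\cJ+C_d\,\EE\int_T\av{|a-1|^2}$, which is harmless.

The terms $\mu r+h\nu$ are unchanged outside $S$, and harmless in $S$ by the
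same bounds. So the glued state has
$\cE(1)\le\sum_i\EE\,\cE_{\varrho_i}(\psi^21_{U_i})$ up to a harmless quantity.
Finally, $\psi^21_{U_i}-\sum_{c\subset U_i}\theta_c$ is supported near
$\partial U_i$ and has two derivatives bounded by $C_*$. Its energy is harmless
by \eqref{dom} with the weight $\sum_{c\in\partial U_i}\tau_c$. \qed

\subsection{Proof of Theorem \ref{thm:shape}}\label{ss:shape}

Approximating $\Psi_N$ in the form norm, we may assume that it has compact
support. Then \eqref{per} applies to it. Let $\mathrm{def}(\cL')\ge0$ be the
relative amount by which $\Per\cL'$ exceeds the perimeter of a ball of the same
volume. By \eqref{upper} and \eqref{per} its mean is at most $C\delta^{1/3}$.
The quantitative isoperimetric inequality \cite{FMP} states that $\cL'$ differs
from such a ball by a set of volume at most
$C|\cL'|\,\mathrm{def}(\cL')^{1/2}$. Hence, with probability at least
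$1-C\delta^{1/6}$, there is a ball $\mathcal B$ of radius $R_N$ with
\[
\|n-1_{\mathcal B}\|_1\le C\delta^{1/12}m\,.
\]
By Lemma \ref{lem:lower} we also have $\int\cD_{1/\ell}\le m$ with probability
at least $1-\delta$. Both properties depend on the positions only.

Fix such a configuration and a convex set $\Omega$. Let $\Omega'$ be
$\mathcal B\cap\Omega$ or $\mathcal B\setminus\Omega$. Choose $0\le f\le1$
supported in $\Omega'$ and varying on the scale $\delta R_N$, with $f=1$ on
$\Omega'$ except on a set of volume $C\delta m$. Then
$r(f)\ge|\Omega'|-C\delta^{1/12}m$ for large $N$. By \eqref{charge},
$|\nu(f)|\le C_*R_N^2=o(m)$, uniformly in $\Omega$. So both $r(\Omega')$ and
$r_e(\Omega')$ are at least $|\Omega'|-C\delta^{1/12}m$. Since $r$ and $r_e$
have total mass $m=|\mathcal B|$, these lower bounds for the two choices of
$\Omega'$ imply the upper bounds for $\Omega$. As $\delta$ was arbitrary, the
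theorem follows. \qed

\end{document}
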